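\documentclass[12pt, a4paper]{amsart}

\usepackage[hmargin=30mm, vmargin=25mm, includefoot, twoside]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Q}[thm]{Question}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\N{\mathcal{N}}
\def\Z{\mathcal{Z}}
\def\eps{\varepsilon}
\def\dom{\mathrm{dom}}
\def\Tr{\mathrm{Tr}}
\def\lin{\mathrm{span}}
\def\dd{\,\mathrm{d}}
\def\ii{\mathrm{i}}

\begin{document}

\title{Uniform property $\Gamma$ for crossed products and minimality}
\author{Claude}
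\date{Autonomous unpublished manuscript}

\thanks{Keywords: Cartan subalgebras, crossed products, minimal actions, Toms--Winter conjecture, uniform property $\Gamma$.}

\begin{abstract}
Let $G$ be a countable amenable group acting minimally on an infinite compact metrisable space $X$. We prove that $C(X)\rtimes G$ has uniform property $\Gamma$. The action need not be free in any sense, and neither the small boundary property nor a Rokhlin property is assumed.

We deduce that the Toms--Winter conjecture holds for two classes: 1) all simple crossed products of infinite compact metrisable spaces by countable amenable groups; 2) all simple, separable, unital, infinite-dimensional nuclear $C^*$-algebras having a Cartan subalgebra with finite-dimensional spectrum.
\end{abstract}


\maketitle

\section{Introduction}\label{sec:intro}

Over the last decade, much effort has gone into the regularity of crossed products $C(X)\rtimes G$ by amenable groups (see, \emph{e.g.}, \cite{EN26a, GGGKN, GL26, KS20, Nar24, Niu22}). The guiding problem is the Toms--Winter conjecture. It predicts that finite nuclear dimension, $\Z$-stability and strict comparison are equivalent for simple, separable, unital, infinite-dimensional nuclear $C^*$-algebras. The first two conditions are equivalent \cite{CETWW, Win12} and imply the third \cite{Ror04}, and the remaining implication holds in the presence of \emph{uniform property $\Gamma$} \cite{CETW}. This property asks for approximately central projections which divide all tracial states simultaneously (see Definition~\ref{defn:Gamma}). It was asked in \cite{CETW} whether it is automatic for such algebras, and Toms \cite{Toms26} has recently given a counterexample.

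For crossed products, Kerr and Szab\'o \cite{KS20} obtained uniform property $\Gamma$ for free actions with the small boundary property. Their machinery was extended to essentially free actions in \cite{GGGKN}, and related results for groupoids appear in \cite{EN26b}. In this approach the projections come from $C(X)$, which for free actions is possible only under the small boundary property \cite{KLTV}. Without that property, Vaccaro \cite{Vac26} obtained uniform property $\Gamma$ from stable rank one and a tracial form of locally finite nuclear dimension, which covers free minimal actions of FC groups. The Toms--Winter conjecture is also known for free minimal actions with comparison and the uniform Rokhlin property (see \cite{Nar24}). However, it is an open problem whether every free minimal action of an amenable group has the uniform Rokhlin property \cite{Nar24}.

Moreover, simplicity of $C(X)\rtimes G$ only requires the action to be minimal and \emph{topologically} free \cite{AS94}. Joseph \cite{Jos24} found such actions which are not essentially free. Their crossed products carry tracial states which are not determined by invariant measures \cite{KTT90}, and F{\o}lner towers cannot almost fill the space. This leads to the following question:

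\begin{Q}\label{Q:main}
Does every simple crossed product of an infinite compact metrisable space by a countable amenable group have uniform property $\Gamma$? In particular, does it satisfy the Toms--Winter conjecture?
\end{Q}

Our main tool is a matrix of signs, placed on towers whose shapes are \emph{not} required to be F{\o}lner. Minimality alone provides such towers of any height $N$, and hence matrix units $e_{ij}$ in the uniform tracial ultrapower. We show that the signs can be chosen so that $S=N^{-1/2}\sum_{i,j}\pm e_{ij}$ satisfies
\[
\Big|\tau(SxSy)-\frac1N\sum_{i,j=1}^N\tau(e_{ij}xe_{ji}y)\Big|\leq 11N^{-1/3}
\]
for \emph{all} tracial states $\tau$ and \emph{all} contractive normalisers $x,y$ of $C(X)$ (see Lemma~\ref{lem:covariance}). The reason is that a normaliser meets a tower in one of only $N^N$ patterns, whereas there are about $N^2/2$ signs to choose. Nuclearity then turns $S$ into almost central elements. The argument applies to regular inclusions (see Definition~\ref{defn:regular}), and it gives the main result of this paper:

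\begin{introthm}[Theorem~\ref{thm:main}]
Let $A$ be a separable unital nuclear $C^*$-algebra with a tracial state, and $C(X)\subseteq A$ be a regular and minimal unital inclusion with $X$ infinite. Assume that at least one of the following holds:
\begin{enumerate}
\item $A$ is generated by the unitaries which normalise $C(X)$;
\item $X$ has finite covering dimension.
\end{enumerate}
Then $A$ has uniform property $\Gamma$.
\end{introthm}

The first case answers Question~\ref{Q:main} affirmatively, even without simplicity:

\begin{introcor}[Corollary~\ref{cor:crossed}]
Let $G$ be a countable amenable group acting minimally on an infinite compact metrisable space $X$. Then $C(X)\rtimes G$ has uniform property $\Gamma$. If the action is also topologically free, then the following are equivalent:
\begin{enumerate}
\item $C(X)\rtimes G$ has finite nuclear dimension;
\item $C(X)\rtimes G$ is $\Z$-stable;
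\item $C(X)\rtimes G$ has strict comparison.
\end{enumerate}
\end{introcor}

The second case applies to twisted \'etale groupoids with arbitrary amenable isotropy (see Corollary~\ref{cor:groupoid}), and it yields the following:

\begin{introcor}[Corollary~\ref{cor:Cartan}]
The Toms--Winter conjecture holds for every simple, separable, unital, infinite-dimensional nuclear $C^*$-algebra which has a Cartan subalgebra with finite-dimensional spectrum.
\end{introcor}

\section{Preliminaries}\label{sec:prelim}

\subsection{Uniform tracial ultrapowers}

Let $A$ be a separable unital $C^*$-algebra whose space $T(A)$ of tracial states is non-empty. For $a\in A$ and $\tau\in T(A)$, we write
\[
\|a\|_{2,\tau}:=\tau(a^*a)^{1/2},\qquad \|a\|_{2,u}:=\sup_{\tau\in T(A)}\|a\|_{2,\tau},\qquad \|a\|_T:=\sup_{\tau\in T(A)}|\tau(a)|.
\]
Note that $\|a\|_T\leq\|a\|_{2,u}\leq\|a\|$. Fix a free ultrafilter $\omega$ on $\mathbb N$. The \emph{uniform tracial ultrapower} of $A$ is
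\[
A^\omega:=\ell^\infty(A)\big/\{(a_n)_n:\lim_{n\to\omega}\|a_n\|_{2,u}=0\}.
\]
We use the same symbol for an element of $A$ and its image in $A^\omega$. Each sequence $(\tau_n)_n$ in $T(A)$ defines a \emph{limit trace} $(a_n)_n\mapsto\lim_{n\to\omega}\tau_n(a_n)$ on $A^\omega$, and $T_\omega(A)$ denotes the set of limit traces. If $a\in A^\omega$ is represented by $(a_n)_n$, then
\begin{equation}\label{EQ:Los}
\sup_{\tau\in T_\omega(A)}|\tau(a)|=\lim_{n\to\omega}\|a_n\|_T,\qquad
\sup_{\tau\in T_\omega(A)}\mathrm{Re}\,\tau(a)=\lim_{n\to\omega}\sup_{\tau\in T(A)}\mathrm{Re}\,\tau(a_n).
\end{equation}

\begin{defn}[\cite{CETWW}]\label{defn:Gamma}
We say that $A$ has \emph{uniform property $\Gamma$} if for every $k\in\mathbb N$ there are pairwise orthogonal projections $p_1,\dotsc,p_k\in A^\omega\cap A'$ with sum $1$ such that $\tau(p_ia)=\tau(a)/k$ for all $i$, all $a\in A$ and all $\tau\in T_\omega(A)$.
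\end{defn}

The next fact is standard. We include its proof because the constant $1$ will matter.

\begin{lem}\label{lem:tracial functional}
Let $\psi$ be a bounded linear functional on $A$ with $\psi(ab)=\psi(ba)$ for all $a,b\in A$. Then $|\psi(a)|\leq\|\psi\|\cdot\|a\|_T$ for all $a\in A$.
\end{lem}

\begin{proof}
By uniqueness of the Jordan decomposition, $\psi$ is a linear combination of finitely many tracial states. Let $\pi$ be the GNS representation of their average. Then $\psi$ induces a normal tracial functional $\tilde\psi$ of the same norm on the finite von Neumann algebra $\pi(A)''$. If $E_Z$ denotes the centre-valued trace, then $\tilde\psi=\tilde\psi\circ E_Z$. For each character $\chi$ of the centre, $\chi\circ E_Z\circ\pi$ belongs to $T(A)$. Hence $\|E_Z(\pi(a))\|\leq\|a\|_T$, and the lemma follows.
\end{proof}

\subsection{Normalisers}

Let $D=C(X)$ be a commutative $C^*$-subalgebra of $A$ containing the unit. An element $n\in A$ is a \emph{normaliser} if $nDn^*\cup n^*Dn\subseteq D$. The set $\N$ of contractive normalisers is closed under products and adjoints. For a normaliser $n$, we set $\dom(n):=\{x\in X:(n^*n)(x)>0\}$. By \cite{Kum86} (see also \cite[Section~4]{Ren08}), there is a homeomorphism $\theta_n:\dom(n)\to\dom(n^*)$ with $\theta_{n^*}=\theta_n^{-1}$ such that
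\begin{equation}\label{EQ:theta}
(n^*fn)(x)=f(\theta_n(x))\cdot(n^*n)(x)\quad\text{for}\quad f\in D,\ x\in\dom(n).
\end{equation}
Functions with compact support in an open subset of $X$ are always extended by zero. For $g\in C_c(\dom(n))$ with $0\leq g\leq1$, we define $n[g]:=n\cdot(g/n^*n)^{1/2}$. It follows from (\ref{EQ:theta}) that $n[g]\in\N$ and
\begin{equation}\label{EQ:cutdown}
n[g]^*n[g]=g,\qquad n[g]n[g]^*=g\circ\theta_n^{-1}.
\end{equation}
For $\tau\in T(A)$, let $\mu_\tau$ be the probability measure on $X$ given by $\tau|_D$. By (\ref{EQ:cutdown}), every $\theta_n$ preserves $\mu_\tau$.

\begin{defn}\label{defn:regular}
The inclusion $D\subseteq A$ is \emph{regular} if $\lin\,\N$ is dense in $A$. It is \emph{minimal} if no proper closed two-sided ideal of $A$ contains a non-zero element of $D$.
\end{defn}

In particular, the inclusion is minimal whenever $A$ is simple.

\begin{lem}\label{lem:minimal}
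Assume that $D\subseteq A$ is minimal, and let $\mathcal S$ be a set of normalisers whose linear span is dense in $A$.
\begin{enumerate}
\item For every non-empty open $V\subseteq X$, we have $X=\bigcup_{n\in\mathcal S}\theta_n(V\cap\dom(n))$.
\item If $X$ is infinite, then for every $\delta>0$ there is a non-empty open $U\subseteq X$ with $\mu_\tau(U)\leq\delta$ for all $\tau\in T(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a non-zero positive $f\in C_0(V)$. Given $x\in X$, let $\phi$ be a state on $A$ extending the evaluation at $x$. By minimality, the span of $\mathcal SfA$ is dense in $A$. So $\phi(nfb)\neq0$ for some $n\in\mathcal S$ and $b\in A$. The Cauchy--Schwarz inequality gives $(nf^2n^*)(x)\neq0$. By (\ref{EQ:theta}), this means that $x\in\dom(n^*)$ and $\theta_n^{-1}(x)\in V$.

(2) Fix $x\in X$. By (1), the points $\theta_n(x)$, for normalisers $n$ with $x\in\dom(n)$, form a dense and hence infinite set. Choose $m\geq1/\delta$ distinct points $\theta_{n_1}(x),\dotsc,\theta_{n_m}(x)$. A sufficiently small open neighbourhood $U$ of $x$ has disjoint images $\theta_{n_1}(U),\dotsc,\theta_{n_m}(U)$, so $\mu_\tau(U)\leq1/m$.
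\end{proof}

\noindent\textbf{Convention: In Sections~\ref{sec:towers}--\ref{sec:Gamma}, $A$ is a separable unital $C^*$-algebra with $T(A)\neq\emptyset$, and $D=C(X)\subseteq A$ is a regular unital inclusion.}

\subsection{Approximate diagonals}

Let $A\widehat\otimes A$ be the projective tensor product, with norm $\|\cdot\|_\wedge$, bimodule structure $x\cdot(a\otimes b)\cdot y=xa\otimes by$ and multiplication map $m(a\otimes b)=ab$. Nuclearity enters our proof only through the following theorem of Haagerup.

\begin{thm}[{\cite[Theorem~3.1]{Haa83}}]\label{thm:Haagerup}
Let $A$ be a unital nuclear $C^*$-algebra. Then the weak$^*$-closed convex hull of $\{a\otimes a^*:\|a\|\leq1\}$ in $(A\widehat\otimes A)^{**}$ contains an element $M$ such that $m^{**}(M)=1$ and $x\cdot M=M\cdot x$ for all $x\in A$.
\end{thm}

\begin{cor}\label{cor:diagonal}
Let $A$ be unital and nuclear, $A_0\subseteq A$ be a dense subspace, $\F\subseteq A$ be a finite set of unitaries and $\eps>0$. Then there are $a_1,\dotsc,a_d\in A_0$ such that
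\[
\Big\|\sum_{i=1}^da_ia_i^*-1\Big\|<\eps\quad\text{and}\quad\Big\|\sum_{i=1}^d\big(ua_i\otimes a_i^*u^*-a_i\otimes a_i^*\big)\Big\|_\wedge<\eps^2\quad\text{for }u\in\F.
\]
\end{cor}

\begin{proof}
Let $(M_\alpha)_\alpha$ be a net in the convex hull converging weak$^*$ to $M$. Then $m(M_\alpha)-1$ and $u\cdot M_\alpha\cdot u^*-M_\alpha$ converge weakly to $0$. By the Hahn--Banach theorem, a convex combination of the $M_\alpha$ satisfies both inequalities. We absorb the square roots of the convex weights into the $a_i$, and then perturb the $a_i$ into $A_0$.
\end{proof}

\section{Minimal inclusions and matrix units}\label{sec:towers}

The aim of this section is to construct large matrix algebras out of normalisers. Let $D^\omega$ be the image of $\ell^\infty(D)$ in $A^\omega$, and $\N_\omega$ be the set of contractive normalisers of $D^\omega$ in $A^\omega$. Every sequence in $\N$ represents an element of $\N_\omega$.

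\begin{defn}\label{defn:divisible}
We say that $D\subseteq A$ is \emph{divisible} if for every $N\in\mathbb N$ there are matrix units $(e_{ij})_{i,j=1}^N$ in $\N_\omega$ with $e_{ii}\in D^\omega$ and $\sum_ie_{ii}=1$.
\end{defn}

We will consider the following two conditions:
\begin{itemize}
\item[(U)] $A$ is generated by its unitary normalisers;
\item[(F)] $X$ has finite covering dimension.
\end{itemize}
They are used only in the next lemma.

\begin{lem}\label{lem:cutoffs}
Assume that $D\subseteq A$ is minimal and satisfies \textup{(U)} or \textup{(F)}. Then there is an integer $q\geq0$ with the following property. For every non-empty open $U\subseteq X$, there are normalisers $n_1,\dotsc,n_L$ and functions $f_l\in C_c(U\cap\dom(n_l))$ with $0\leq f_l\leq1$ such that:
\begin{enumerate}
\item the sets $\theta_{n_l}(\{f_l=1\})$ cover $X$;
\item for each $x\in X$, at most $q$ of the numbers $f_l(x)$ belong to $(0,1)$.
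\end{enumerate}
\end{lem}

\begin{proof}
Write $\varphi(t):=\min\{1,\max\{0,t\}\}$. First we assume (U). The unitary normalisers form a group, so their span is dense. Take $w\in C_c(U)$ with $0\leq w\leq1$ and $w=1$ on a non-empty open set $V$. By Lemma~\ref{lem:minimal} and compactness, there are unitary normalisers $n_1,\dotsc,n_L$ with $X=\bigcup_l\theta_{n_l}(V)$. Then $f_l:=\varphi(Lw-l+1)$ works with $q=1$.

Now we assume (F), and set $q:=\dim X$. By Lemma~\ref{lem:minimal} and compactness, there are normalisers $n_l$ and functions $h_l\in C_c(U\cap\dom(n_l))$ with $0\leq h_l\leq1$ such that the sets $\theta_{n_l}(\{h_l=1\})$, $l=1,\dotsc,L$, cover $X$. Using a partition of unity subordinate to a fine open cover of multiplicity at most $q+1$, we obtain a continuous map $g=(g_l)_l:X\to\RR^L$ with $\|g_l-h_l\|_\infty<1/4$ whose image lies in finitely many simplices of dimension at most $q$.

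The projection of $g(X)$ to any $q+1$ coordinates is a compact null set. Hence there are $t_1,\dotsc,t_L\in(1/3,2/3)$ and $\eta\in(0,1/12)$ such that, for each $x\in X$, we have $|g_l(x)-t_l|\leq\eta$ for at most $q$ indices $l$. Set $f_l:=\varphi((g_l-t_l)/\eta)$. Then $f_l=1$ on $\{h_l=1\}$, $f_l=0$ on $\{h_l=0\}$, and (2) holds.
\end{proof}

We next assign the points of $X$ to points of a small open set, and cut the resulting fibres into pieces of equal size. The use of non-integer lengths is reminiscent of the Rokhlin lemma of Lindenstrauss \cite{Lin99}.

\begin{lem}\label{lem:towers}
Assume that $D\subseteq A$ is minimal and satisfies \textup{(U)} or \textup{(F)}, and that $X$ is infinite. Let $N\in\mathbb N$ and $\eps>0$. Then there are finitely many open sets $V_s\subseteq X$ and normalisers $n_{s,1},\dotsc,n_{s,N}$ with $V_s\subseteq\dom(n_{s,i})$ such that the sets $\theta_{n_{s,i}}(V_s)$ are pairwise disjoint and
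\[
N\sum_s\mu_\tau(V_s)>1-\eps\quad\text{for all}\quad\tau\in T(A).
\]
\end{lem}

\begin{proof}
The sets $V_s$ are allowed to overlap or repeat, so it suffices to prove the lemma with $N$ replaced by a multiple $K$ of $N$. We take $K$ with $1/(K+1)<\eps/2$. Let $q$ be as in Lemma~\ref{lem:cutoffs}. By Lemma~\ref{lem:minimal}, there is a non-empty open set $U$ with $K(1+4q)\mu_\tau(U)\leq\eps/2$ for all $\tau$. Take $n_l$ and $f_l$ from Lemma~\ref{lem:cutoffs}, write $\theta_l:=\theta_{n_l}$, and define continuous functions
\[
\chi_l:=f_l\circ\theta_l^{-1},\qquad p_l:=\chi_l\prod_{k<l}(1-\chi_k),\qquad\psi_l:=p_l\circ\theta_l,\qquad c_l:=\sum_{k\leq l}\psi_k,
\]
with $c_0:=0$. Then $\sum_lp_l=1$, and each $\psi_l$ is supported in $U\cap\dom(n_l)$.

Let $m(a)$ be the number of $l$ with $0<\psi_l(a)<1$. If $0<p_l(x)<1$, then either $0<\chi_l(x)<1$, or $l$ is the first index with $\chi_l(x)=1$ and $0<\chi_k(x)<1$ for some $k<l$. So at each point there are at most twice as many non-integer values among the $p_l$ as among the $\chi_l$. For $\mu=\mu_\tau$, invariance now gives
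\begin{equation}\label{EQ:integrals}
\int_Uc_L\dd\mu=1\quad\text{and}\quad\int_Um\dd\mu\leq2\sum_l\mu(\{0<f_l<1\})\leq2q\mu(U).
\end{equation}

Choose distinct numbers $\alpha_0,\alpha_1,\dotsc\in(0,1)$, and set
\[
\beta_{j,i}:=j(K+1)+\alpha_j+i-1\quad\text{for}\quad j\geq0,\ 1\leq i\leq K.
\]
These numbers are at mutual distance at least $1$, so an interval $(c_{l-1}(a),c_l(a))$ contains at most one of them. For $s=(j,l_1,\dotsc,l_K)$, we put $n_{s,i}:=n_{l_i}$ and
\[
V_s:=\{a\in X:c_{l_i-1}(a)<\beta_{j,i}<c_{l_i}(a)\text{ and }\psi_{l_i}(a)>1/2\text{ for all }i\}.
\]
These sets are open, and only finitely many of them are non-empty because $c_L\leq L$.

Suppose that $x=\theta_{l_i}(a)$ with $a\in V_s$. Then $p_{l_i}(x)>1/2$, so $x$ determines $l_i$ and hence $a$. The interval $(c_{l_i-1}(a),c_{l_i}(a))$ determines $(j,i)$, and then $a$ and $j$ determine $s$. Therefore the sets $\theta_{n_{s,i}}(V_s)$ are pairwise disjoint.

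Finally, fix $a\in U$. There are at least $c_L(a)/(K+1)-1$ indices $j$ with $\beta_{j,K}<c_L(a)$. For such a $j$, the point $a$ belongs to some $V_{(j,l_1,\dotsc,l_K)}$, unless one of the $\beta_{j,i}$ equals some $c_l(a)$ or lies in an interval $(c_{l-1}(a),c_l(a))$ of length less than $1$. The numbers $c_l(a)$ have at most $m(a)$ different non-zero fractional parts, and the $\alpha_j$ are distinct. So the first possibility excludes at most $m(a)$ indices $j$, and so does the second. By (\ref{EQ:integrals}), we obtain
\[
K\sum_s\mu(V_s)\geq K\int_U\Big(\frac{c_L}{K+1}-1-2m\Big)\dd\mu\geq\frac K{K+1}-K(1+4q)\mu(U)>1-\eps.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:divisible}
Assume that $D\subseteq A$ is minimal and satisfies \textup{(U)} or \textup{(F)}, and that $X$ is infinite. Then $D\subseteq A$ is divisible.
\end{prop}

\begin{proof}
Given $N$ and $\eps$, take $V_s$ and $n_{s,i}$ from Lemma~\ref{lem:towers}. Each indicator function $1_{V_s}$ is an increasing limit of functions in $C_c(V_s)$. As $T(A)$ is compact, there are $g_s\in C_c(V_s)$ with $0\leq g_s\leq1$ and $N\sum_s\tau(g_s)>1-\eps$ for all $\tau\in T(A)$. Set
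\[
v_{s,i}:=n_{s,i}[g_s],\qquad f_{ij}:=\sum_sv_{s,i}v_{s,j}^*,\qquad h:=\sum_if_{ii}.
\]
By (\ref{EQ:cutdown}) and disjointness, we have $v_{s,i}^*Dv_{s',i'}=0$ whenever $(s,i)\neq(s',i')$. It follows that each $f_{ij}$ is a normaliser, that $f_{ii}$ and $h$ are positive contractions in $D$, and that
\[
f_{ij}^*=f_{ji},\qquad f_{ij}f_{kl}=\delta_{jk}\,hf_{il}.
\]
In particular, $f_{ij}\in\N$. Moreover, $\tau(h)>1-\eps$ for all $\tau$, so $\|1-h\|_{2,u}^2\leq\eps$. Letting $\eps$ run through a null sequence, we obtain the required matrix units in $A^\omega$.
\end{proof}

\section{Sign matrices and almost central elements}\label{sec:signs}

We begin with a statement about scalar matrices. Write $[N]:=\{1,\dotsc,N\}$. For a symmetric matrix $\sigma\in\{\pm1\}^{N\times N}$ and arbitrary maps $\kappa,\lambda:[N]\to[N]$, we define an $N\times N$ matrix by
\[
R^{\kappa,\lambda}_{ij}:=\sigma_{ij}\,\sigma_{\kappa(j)\lambda(i)}-\delta_{\kappa(j),j}\,\delta_{\lambda(i),i}.
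\]

\begin{lem}\label{lem:signs}
For all sufficiently large $N$, there is a symmetric $\sigma\in\{\pm1\}^{N\times N}$ such that, in the operator norm,
\[
\|\sigma\|\leq10\sqrt N\quad\text{and}\quad\|R^{\kappa,\lambda}\|\leq11N^{2/3}\quad\text{for all }\kappa,\lambda:[N]\to[N].
\]
\end{lem}

\begin{proof}
We choose the signs $\sigma_{ij}=\sigma_{ji}$ independently and uniformly for the sets $\{i,j\}$. Let $\mathcal K$ be a $1/4$-net in the unit sphere of $\RR^N$ with $|\mathcal K|\leq9^N$. Every real matrix $R$ satisfies $\|R\|\leq2\max_{u,v\in\mathcal K}|u^TRv|$. For unit vectors $u,v$ and fixed numbers $\gamma_{ij}\in[-1,1]$, the sum $\sum_{i,j}u_iv_j\gamma_{ij}\sigma_{ij}$ is a linear combination of independent signs whose squared coefficients add up to at most $2$. So Hoeffding's inequality gives
\begin{equation}\label{EQ:Hoeffding}
\mathbb P\Big(\Big|\sum_{i,j}u_iv_j\gamma_{ij}\sigma_{ij}\Big|>t\Big)\leq2e^{-t^2/4}.
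\end{equation}
In particular, $\mathbb P(\|\sigma\|>10\sqrt N)\leq2\cdot81^Ne^{-25N/4}$, which tends to $0$.

Now fix $\kappa$ and $\lambda$. We call $(i,j)$ \emph{exceptional} if $\{\kappa(j),\lambda(i)\}=\{i,j\}$. For such a pair, $R^{\kappa,\lambda}_{ij}=0$ unless $i\neq j$, $\kappa(j)=i$ and $\lambda(i)=j$, in which case the entry is $1$. Hence the exceptional entries form a matrix of norm at most $1$. Let $R'$ be the matrix formed by the other entries, which are equal to $\sigma_{ij}\sigma_{\kappa(j)\lambda(i)}$.

Consider the graph whose vertices are the sets $\{i,j\}$, with an edge from $\{i,j\}$ to $\{\kappa(j),\lambda(i)\}$ for each non-exceptional pair $(i,j)$. It has no loops, and each vertex emits at most two edges. Thus every non-empty subgraph has a vertex of degree at most $4$, and there is a proper colouring with $5$ colours. We split $u^TR'v$ into five sums according to the colour of $\{i,j\}$. Conditioned on the signs of the other four colours, each of these sums has the form considered in (\ref{EQ:Hoeffding}). Therefore $\mathbb P(|u^TR'v|>5t)\leq10e^{-t^2/4}$, and so
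\[
\mathbb P\big(\|R^{\kappa,\lambda}\|>10t+1\text{ for some }\kappa,\lambda\big)\leq10\cdot N^{2N}\cdot81^N\cdot e^{-t^2/4}.
\]
For $t=N^{2/3}$ the right-hand side tends to $0$, which finishes the proof.
\end{proof}

Assume now that $D\subseteq A$ is divisible. For large $N$, we fix matrix units $(e_{ij})$ as in Definition~\ref{defn:divisible} and $\sigma$ as in Lemma~\ref{lem:signs}. We define
\[
S:=\frac1{\sqrt N}\sum_{i,j}\sigma_{ij}e_{ij}\quad\text{and}\quad\Phi(x):=\frac1N\sum_{i,j}e_{ij}xe_{ji}\quad\text{for}\quad x\in A^\omega.
\]
Then $S$ is self-adjoint with $\|S\|\leq10$. The map $\Phi$ is a conditional expectation onto the commutant of the matrix units in $A^\omega$, and it preserves every tracial state.

For $x\in\lin\,\N_\omega$, we set
\[
\ell(x):=\inf\Big\{\sum_k|t_k|:x=\sum_kt_kx_k\text{ with }t_k\in\mathbb C,\ x_k\in\N_\omega\Big\}.
\]
This is a submultiplicative norm which dominates $\|\cdot\|$ and does not depend on $N$. If $x\in\N_\omega$ and $j$ is fixed, then $\sum_ie_{ij}xe_{ji}\in\N_\omega$, because the projections $e_{ii}$ commute with $D^\omega$. Hence
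\begin{equation}\label{EQ:ell}
\ell(\Phi(x))\leq\ell(x)\quad\text{for}\quad x\in\lin\,\N_\omega.
\end{equation}

The following estimate is the heart of the paper. Note that it makes no assumption on the trace.

\begin{lem}\label{lem:covariance}
For every tracial state $\tau$ on $A^\omega$ and all $x,y\in\lin\,\N_\omega$, we have
\[
|\tau(Sy)|\leq N^{-1/2}\ell(y)\quad\text{and}\quad|\tau(SxSy)-\tau(\Phi(x)y)|\leq11N^{-1/3}\ell(x)\ell(y).
\]
\end{lem}

\begin{proof}
It suffices to prove the bounds $N^{-1/2}$ and $11N^{-1/3}$ for $x,y\in\N_\omega$. We work in the von Neumann algebra generated by the GNS representation of $\tau$, and denote by $\mathcal D$ the weak closure of the image of $D^\omega$.

Set $x_{jk}:=e_{1j}xe_{k1}$ and $y_{li}:=e_{1l}ye_{i1}$. These are normalisers, so their left and right support projections belong to $\mathcal De_{11}$. Since $x^*e_{jj}x$ and $ye_{ii}y^*$ lie in $D^\omega$, we have
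\[
x_{jk}^*x_{jk'}=0\quad\text{for }k\neq k',\qquad y_{li}y_{l'i}^*=0\quad\text{for }l\neq l'.
\]
Hence there are projections $p_{jk},q_{li}\in\mathcal D$ such that
\[
\sum_kp_{jk}=e_{11}=\sum_lq_{li},\qquad p_{jk}x_{jk}=x_{jk},\qquad y_{li}q_{li}=y_{li}.
\]
As $\tau(e_{il}y)=\tau(y_{li})$ and $\tau(e_{11})=1/N$, we already obtain
\[
|\tau(Sy)|\leq N^{-1/2}\sum_{i,l}|\tau(y_{li}q_{li})|\leq N^{-1/2}\sum_{i,l}\tau(q_{li})=N^{-1/2}.
\]

Since $\mathcal D$ is commutative, the elements
\[
r_{\kappa,\lambda}:=\prod_jp_{j\kappa(j)}\prod_iq_{\lambda(i)i},\qquad\kappa,\lambda:[N]\to[N],
\]
are pairwise orthogonal projections with sum $e_{11}$. Therefore
\[
\tau(e_{ij}xe_{kl}y)=\tau(x_{jk}y_{li})=\sum_{\kappa,\lambda}\tau(r_{\kappa,\lambda}x_{jk}y_{li}r_{\kappa,\lambda})=\sum_{\kappa,\lambda}\delta_{\kappa(j),k}\,\delta_{\lambda(i),l}\,\langle\eta^{\kappa,\lambda}_i,\xi^{\kappa,\lambda}_j\rangle,
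\]
where $\eta_i^{\kappa,\lambda}:=y_{\lambda(i)i}\,r_{\kappa,\lambda}$ and $\xi_j^{\kappa,\lambda}:=x_{j\kappa(j)}^*\,r_{\kappa,\lambda}$ are vectors in $L^2(\tau)$ of norm at most $\tau(r_{\kappa,\lambda})^{1/2}$. Inserting this into the definitions of $S$ and $\Phi$ gives
\[
\tau(SxSy)-\tau(\Phi(x)y)=\frac1N\sum_{\kappa,\lambda}\sum_{i,j}R^{\kappa,\lambda}_{ij}\langle\eta_i^{\kappa,\lambda},\xi_j^{\kappa,\lambda}\rangle.
\]
The inner sum has modulus at most $\|R^{\kappa,\lambda}\|\cdot N\tau(r_{\kappa,\lambda})$. By Lemma~\ref{lem:signs}, the whole expression has modulus at most $11N^{2/3}\tau(e_{11})=11N^{-1/3}$.
\end{proof}

Thus, up to second order, $S$ behaves like an operator-valued semicircular element with covariance $\Phi$ in the sense of Shlyakhtenko \cite{Shl99}. This allows us to move vectors from the basic construction of $\Phi$ into $A^\omega$. Almost central vectors in the basic construction are provided by the Powers--St{\o}rmer inequality, as in the work of Connes \cite{Con76}.

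\begin{prop}\label{prop:almost central}
Assume that $A$ is nuclear and $D\subseteq A$ is divisible. Then for every finite $\F\subseteq A$ and $\eps>0$, there is a norm-bounded sequence $(z_n)_n$ of self-adjoint elements of $A$ such that:
\begin{enumerate}
\item $\limsup_n\|[z_n,x]\|_{2,u}\leq\eps$ for all $x\in\F$;
\item $\lim_n\|z_ny\|_T=0$ for all $y\in A$;
\item $\liminf_n\inf_{\tau\in T(A)}\tau(z_n^2)>1/2$;
\item $\limsup_n\sup_{\tau\in T(A)}\big(\tau(z_n^2y)-2\tau(y)\big)\leq0$ for all positive $y\in A$.
\end{enumerate}
\end{prop}

\begin{proof}
As $A$ is spanned by its unitaries, we may assume that $\F$ consists of unitaries and that $\eps<1/10$, and it suffices to prove (1) with $3\eps$. Take $a_1,\dotsc,a_d\in\lin\,\N$ from Corollary~\ref{cor:diagonal}. We also fix a real polynomial $Q$ such that $P(t):=tQ(t)$ satisfies
\begin{equation}\label{EQ:P}
P(t)^2\leq t\quad\text{and}\quad|P(t)-\sqrt t|\leq\eps/\sqrt d\quad\text{for}\quad t\in[0,2].
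\end{equation}
Any sufficiently good uniform approximation $Q$ of $(t+\eta)^{-1/2}$ will do, for small $\eta>0$. These choices are made before $N$.

For large $N$, let $(e_{ij})$, $S$ and $\Phi$ be as above. The matrix $H:=(\Phi(a_i^*a_j))_{i,j}\in M_d(A^\omega)$ satisfies $0\leq H\leq2$, and its entries commute with the matrix units. We define
\[
b_i:=\sum_jQ(H)_{ij}a_j^*\quad\text{and}\quad Z_N:=\sum_ia_iSb_i\in A^\omega.
\]
The element $Z_N$ is self-adjoint, because $Q(H)$ is self-adjoint and its entries commute with $S$. By (\ref{EQ:ell}), there is a constant $\Lambda$ \emph{independent of $N$} with $\sum_i\ell(a_i)\ell(b_i)\leq\Lambda$. In particular, $\|Z_N\|\leq10\Lambda$.

We now compare $Z_N$ with an element of $A^\omega\otimes M_N$. Identify $A^\omega$ with $A^\omega\otimes1$, and let $\mathsf E_{ij}$ be the standard matrix units of $M_N$. For $\tau\in T_\omega(A)$, set
\[
e:=\frac1N\sum_{i,j}e_{ij}\otimes\mathsf E_{ij}\quad\text{and}\quad\hat\tau:=N\cdot\tau\otimes\Tr_N,
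\]
where $\Tr_N$ is the unnormalised trace. Then $e$ is a projection commuting with the range of $\Phi$, and a direct calculation gives
\begin{equation}\label{EQ:Jones}
exe=\Phi(x)e\quad\text{and}\quad\hat\tau(xey)=\tau(xy)\quad\text{for}\quad x,y\in A^\omega.
\end{equation}
We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the seminorms associated to $\hat\tau$. Define
\[
\Delta:=\sum_ia_iea_i^*\quad\text{and}\quad\zeta:=P(\Delta).
\]
Then $0\leq\Delta\leq2$. For $k\geq1$, (\ref{EQ:Jones}) shows that $\Delta^k=\sum_{i,j}a_ie(H^{k-1})_{ij}a_j^*$ and $\hat\tau(\Delta^k)=(\tau\otimes\Tr_d)(H^k)$. Hence $\zeta=\sum_ia_ieb_i$, and $\hat\tau(f(\Delta))=(\tau\otimes\Tr_d)(f(H))$ for all $f\in C_0((0,2])$. By (\ref{EQ:P}), we get $\|\zeta-\Delta^{1/2}\|_2\leq\eps$.

Since $\hat\tau(e)=1$, we have $\|xey\|_1\leq\|x\|\|y\|$. So the choice of the $a_i$ and the Powers--St{\o}rmer inequality yield
\[
\|u\Delta^{1/2}u^*-\Delta^{1/2}\|_2^2\leq\|u\Delta u^*-\Delta\|_1\leq\eps^2\quad\text{for}\quad u\in\F.
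\]
We also have $\zeta^2\leq\Delta$ and $\hat\tau(\Delta y)=\tau(\sum_ia_ia_i^*y)$. Altogether, for $u\in\F$ and positive $y\in A$ we obtain
\begin{equation}\label{EQ:zeta}
\|[\zeta,u]\|_2\leq3\eps,\qquad\hat\tau(\zeta^2)\geq(1-2\eps)^2>3/5,\qquad\hat\tau(\zeta^2y)\leq2\tau(y).
\end{equation}

For $x,y\in\lin\,\N$, the trace property and (\ref{EQ:Jones}) give
\begin{align*}
\tau(Z_NxZ_Ny)&=\sum_{i,j}\tau\big(S(b_ixa_j)S(b_jya_i)\big),\\
\hat\tau(\zeta x\zeta y)&=\sum_{i,j}\tau\big(\Phi(b_ixa_j)\,b_jya_i\big).
\end{align*}
So it follows from Lemma~\ref{lem:covariance} that
\[
|\tau(Z_NxZ_Ny)-\hat\tau(\zeta x\zeta y)|\leq11N^{-1/3}\Lambda^2\ell(x)\ell(y),\qquad|\tau(Z_Ny)|\leq N^{-1/2}\Lambda\,\ell(y).
\]
Recall that $\lin\,\N$ is dense in $A$, $\|Z_N\|\leq10\Lambda$ and $\|\zeta\|_2^2\leq2$. Hence both left-hand sides tend to $0$ as $N\to\infty$ for \emph{all} $x,y\in A$, uniformly in $\tau\in T_\omega(A)$. Moreover, $\|[Z_N,u]\|_{2,\tau}^2=2\tau(Z_N^2)-2\tau(Z_NuZ_Nu^*)$, and likewise for $\zeta$. Together with (\ref{EQ:zeta}), this shows that $(Z_N)_N$ satisfies (1)--(4) with respect to $T_\omega(A)$, with $3\eps$ in (1).

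Finally, we represent each $Z_N$ by a sequence of self-adjoint elements of norm at most $10\Lambda$. Fix dense sequences in $A$ and in its positive cone. By (\ref{EQ:Los}), we can choose an entry $z_N$ of the representing sequence for which the quantities in (1)--(4) differ from those of $Z_N$ by at most $1/N$, where $y$ runs through the first $N$ members of the dense sequences. By density and boundedness, $(z_N)_N$ is as required.
\end{proof}

\section{Uniform property $\Gamma$}\label{sec:Gamma}

The norm bound in Proposition~\ref{prop:almost central} depends on $\F$ and $\eps$, so the elements $z_n$ could be concentrated on projections of small trace. We exclude this by taking normalised sums, as in the central limit theorem.

\begin{lem}\label{lem:fourth moment}
Assume that $A$ is nuclear and $D\subseteq A$ is divisible. Then there is a sequence $(w_n)_n$ of self-adjoint elements of $A$ such that $\|[w_n,x]\|_{2,u}\to0$ and $\|w_nx\|_T\to0$ for all $x\in A$, and
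\[
1/2\leq\tau(w_n^2)\leq3,\qquad\tau(w_n^4)\leq21\qquad\text{for all }n\text{ and }\tau\in T(A).
\]
\end{lem}

\begin{proof}
Fix a finite $\F\subseteq A$ and $\eps>0$. Let $(z_n)_n$ be given by Proposition~\ref{prop:almost central}, set $C:=\sup_n\|z_n\|$, and let $m\in\mathbb N$. Starting from $W_0:=0$, we construct $W_k=W_{k-1}+z_{n_k}$ for $k=1,\dotsc,m$ such that, for all $\tau\in T(A)$ and $x\in\F$,
\begin{gather}
k/2\leq\tau(W_k^2)\leq3k,\qquad\|[W_k,x]\|_{2,\tau}^2\leq2k\eps^2,\qquad|\tau(W_kx)|\leq k/m,\label{EQ:second}\\
\tau(W_k^4)\leq\tau(W_{k-1}^4)+36k+4C^3\sqrt{3k}+C^4.\label{EQ:fourth}
\end{gather}

Suppose that $W:=W_{k-1}$ has been constructed, and write $z:=z_n$. When the quantities in (\ref{EQ:second}) are expanded for $W+z$, each term which is linear in $z$ has the form $\tau(zy)$ for a fixed $y\in A$. So it tends to $0$ uniformly in $\tau$, by Proposition~\ref{prop:almost central}(2). The quadratic terms are controlled by (1), (3) and (4) of that proposition. Hence (\ref{EQ:second}) holds for all large $n$. Next, we have
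\[
\tau((W+z)^4)=\tau(W^4)+4\tau(W^3z)+4\tau(W^2z^2)+2\tau(WzWz)+4\tau(Wz^3)+\tau(z^4).
\]
Here $\tau(W^3z)\to0$ uniformly and $|\tau(Wz^3)|\leq C^3\sqrt{3k}$. By the Cauchy--Schwarz inequality and Proposition~\ref{prop:almost central}(4),
\[
|\tau(WzWz)|\leq\tau(W^2z^2)\leq2\tau(W^2)+o(1)\leq6(k-1)+o(1)
\]
uniformly in $\tau$. Thus (\ref{EQ:fourth}) also holds for all large $n$.

Summing (\ref{EQ:fourth}), we get $\tau(W_m^4)\leq18m(m+1)+m(4C^3\sqrt{3m}+C^4)$. So for large $m$, the element $w:=W_m/\sqrt m$ satisfies the two moment bounds in the statement, as well as $\|[w,x]\|_{2,u}\leq2\eps$ and $\|wx\|_T\leq\eps$ for $x\in\F$. Now let $\eps\to0$, and let $\F$ increase to a dense subset of $A$. The two limits extend to all $x\in A$ because $\|w\|_{2,u}\leq\sqrt3$.
\end{proof}

We fix such a sequence $(w_n)_n$. The formula
\[
[e^{\ii sw},x]=\ii\int_0^se^{\ii tw}[w,x]e^{\ii(s-t)w}\dd t
\]
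shows that
\begin{equation}\label{EQ:exp central}
\lim_n\|[e^{\ii sw_n},x]\|_{2,u}=0\quad\text{for}\quad s\in\RR,\ x\in A.
\end{equation}

\begin{lem}\label{lem:contraction}
For $0<s\leq1/6$ and $y\in A$, we have
\[
\limsup_n\|e^{\ii sw_n}y\|_T\leq(1-s^2/4)^{1/2}\|y\|_T.
\]
\end{lem}

\begin{proof}
Choose $\tau_n\in T(A)$ with $|\tau_n(e^{\ii sw_n}y)|=\|e^{\ii sw_n}y\|_T$. After passing to a subsequence which realises the upper limit, we may assume that the functionals $a\mapsto\tau_n(e^{\ii sw_n}a)$ converge weak$^*$ to a functional $\psi$. By (\ref{EQ:exp central}), we have $\psi(ab)=\psi(ba)$ for all $a,b\in A$.

Set $g(t):=e^{\ii t}-\ii t$. Since $\|w_na\|_T\to0$, we have $\psi(a)=\lim_n\tau_n(g(sw_n)a)$. For every real $t$,
\[
|g(t)|^2=1+t^2-2t\sin t\leq1-t^2+t^4/3.
\]
Hence $\|g(sw_n)\|_{2,\tau_n}^2\leq1-s^2/2+7s^4\leq1-s^2/4$, and so $\|\psi\|\leq(1-s^2/4)^{1/2}$. It remains to apply Lemma~\ref{lem:tracial functional}.
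\end{proof}

\begin{lem}\label{lem:Haar}
There is a sequence $(v_n)_n$ of unitaries in $A$ such that $\|[v_n,y]\|_{2,u}\to0$ and $\|v_n^jy\|_T\to0$ for all $y\in A$ and all non-zero integers $j$.
\end{lem}

\begin{proof}
Fix a finite set $\F$ of contractions, $J\in\mathbb N$ and $\eps>0$. Set $s:=1/(6J)$, and choose $\rho$ with $(1-s^2/4)^{1/2}<\rho<1$. We construct unitaries $u_0=1,u_1,u_2,\dotsc$ with
\[
\|[u_k,y]\|_{2,u}<\eps\quad\text{and}\quad\|u_k^jy\|_T\leq\rho^k\quad\text{for}\quad y\in\F,\ 1\leq j\leq J.
\]
Given $u_k$, it follows from (\ref{EQ:exp central}) that $\|(e^{\ii sw_n}u_k)^j-e^{\ii jsw_n}u_k^j\|_{2,u}\to0$. Since $s\leq js\leq1/6$, Lemma~\ref{lem:contraction} gives
\[
\limsup_n\|(e^{\ii sw_n}u_k)^jy\|_T\leq(1-s^2/4)^{1/2}\rho^k<\rho^{k+1}.
\]
Using (\ref{EQ:exp central}) once more, we can take $u_{k+1}:=e^{\ii sw_n}u_k$ for large $n$.

Now take $k$ with $\rho^k<\eps$, and let $\F$, $J$ and $\eps$ vary. This gives the required sequence for $j>0$. The case $j<0$ follows from $\|v^{-j}y\|_T=\|v^jy^*\|_T$.
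\end{proof}

We are now ready to prove the main result.

\begin{thm}\label{thm:main}
Let $A$ be a separable unital nuclear $C^*$-algebra with a tracial state, and $C(X)\subseteq A$ be a regular unital inclusion. If the inclusion is divisible, then $A$ has uniform property $\Gamma$. In particular, this holds if the inclusion is minimal, $X$ is infinite, and at least one of the following is satisfied:
\begin{enumerate}
\item $A$ is generated by the unitaries which normalise $C(X)$;
\item $X$ has finite covering dimension.
\end{enumerate}
\end{thm}

\begin{proof}
Let $(v_n)_n$ be as in Lemma~\ref{lem:Haar}. Approximating by trigonometric polynomials, for $f\in C(\TT)$ and $y\in A$ we get
\[
\|[f(v_n),y]\|_{2,u}\to0\quad\text{and}\quad\Big\|\Big(f(v_n)-\int_\TT f\Big)y\Big\|_T\to0,
\]
where $\TT$ carries the normalised Haar measure. Fix $k\in\mathbb N$. For each $m$, choose continuous functions $f_{1,m},\dotsc,f_{k,m}:\TT\to[0,1]$ with disjoint supports whose integrals are within $1/m$ of $1/k$. As $A$ is separable, we can choose $n_m$ so large that the sequences $(f_{i,m}(v_{n_m}))_m$ represent elements $p_i\in A^\omega\cap A'$ with
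\[
\tau(p_iy)=\tau(y)/k\quad\text{for}\quad y\in A,\ \tau\in T_\omega(A).
\]
The $p_i$ are pairwise orthogonal positive contractions. The positive element $1-\sum_ip_i$ vanishes under every limit trace, so it is $0$. Hence the $p_i$ are projections, and $A$ has uniform property $\Gamma$. The last assertion follows from Proposition~\ref{prop:divisible}.
\end{proof}

\section{Applications}\label{sec:applications}

We will combine Theorem~\ref{thm:main} with the following known result.

\begin{thm}[see \cite{CETW, CETWW, Ror04, Win12}]\label{thm:TW}
Let $A$ be a simple, separable, unital, infinite-dimensional nuclear $C^*$-algebra. Then $A$ has finite nuclear dimension if and only if it is $\Z$-stable, and in this case it has strict comparison. Conversely, if $A$ has a tracial state, uniform property $\Gamma$ and strict comparison, then it is $\Z$-stable.
\end{thm}

\subsection{Crossed products}

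Since $C(X)$ is not required to be maximal abelian in Theorem~\ref{thm:main}, we can allow non-commutative coefficients.

\begin{prop}\label{prop:coefficients}
Let $G$ be a countable amenable group acting on a separable unital nuclear $C^*$-algebra $B$ with a tracial state. Assume that the centre of $B$ contains a $G$-invariant unital subalgebra $C(X)$ such that $X$ is infinite and $G\curvearrowright X$ is minimal. Then $B\rtimes G$ has uniform property $\Gamma$.
\end{prop}

\begin{proof}
As $G$ is amenable, $B\rtimes G$ is nuclear and $B$ has an invariant tracial state, which extends to $B\rtimes G$. The unitaries of $B$ and the canonical unitaries $u_g$ normalise $C(X)$, and together they generate $B\rtimes G$. For a non-zero $f\in C(X)$, minimality of the action provides finitely many translates of $|f|^2$ whose sum is invertible. So the inclusion $C(X)\subseteq B\rtimes G$ is regular and minimal, and Theorem~\ref{thm:main}(1) applies.
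\end{proof}

This gives the answer to Question~\ref{Q:main}:

\begin{cor}\label{cor:crossed}
Let $G$ be a countable amenable group acting minimally on an infinite compact metrisable space $X$. Then $C(X)\rtimes G$ has uniform property $\Gamma$. If the action is also topologically free, then finite nuclear dimension, $\Z$-stability and strict comparison are equivalent for $C(X)\rtimes G$.
\end{cor}

\begin{proof}
The first assertion is Proposition~\ref{prop:coefficients} for $B=C(X)$. By \cite{AS94}, the crossed product is simple if and only if the action is minimal and topologically free. So the second assertion follows from Theorem~\ref{thm:TW}.
\end{proof}

\begin{rem}
The space $X$ has to be infinite, since otherwise the crossed product has a finite-dimensional representation and hence fails uniform property $\Gamma$. Also, uniform property $\Gamma$ cannot be improved to $\Z$-stability in Corollary~\ref{cor:crossed}: the free minimal $\mathbb Z$-actions of Giol and Kerr \cite{GK10} have crossed products without strict comparison.
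\end{rem}

\subsection{\'Etale groupoids and Cartan subalgebras}

For twists and Cartan subalgebras, we follow the terminology of \cite{Ren08}.

\begin{cor}\label{cor:groupoid}
Let $\G$ be a second-countable, locally compact, Hausdorff, amenable and minimal \'etale groupoid whose unit space is infinite, compact and finite-dimensional. Let $\Sigma$ be a twist over $\G$. If $C^*_r(\G,\Sigma)$ has a tracial state, then it has uniform property $\Gamma$.
\end{cor}

\begin{proof}
The algebra is nuclear by \cite{Tak14}. Sections supported in open bisections normalise $C(\G^{(0)})$ and span a dense subspace, so the inclusion is regular. The intersection of a closed ideal with $C(\G^{(0)})$ corresponds to an invariant open subset of $\G^{(0)}$, so the inclusion is minimal. Now apply Theorem~\ref{thm:main}(2).
\end{proof}

\begin{cor}\label{cor:Cartan}
Let $A$ be a simple, separable, unital, infinite-dimensional nuclear $C^*$-algebra which has a Cartan subalgebra with finite-dimensional spectrum. Then finite nuclear dimension, $\Z$-stability and strict comparison are equivalent for $A$.
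\end{cor}

\begin{proof}
A maximal abelian subalgebra of an infinite-dimensional $C^*$-algebra has infinite spectrum. So if $A$ has a tracial state, the result follows from Theorem~\ref{thm:main}(2) and Theorem~\ref{thm:TW}. If $A$ has no tracial state, then strict comparison means that $A$ is purely infinite. In this case $A$ absorbs $\mathcal O_\infty$ by Kirchberg's theorem \cite{KP00}, and hence it is $\Z$-stable. The other implications are contained in Theorem~\ref{thm:TW}.
\end{proof}

\begin{rem}
We do not know whether the dimension assumption can be removed from Corollary~\ref{cor:groupoid}. It is used only in Lemma~\ref{lem:cutoffs}, to control the boundaries of the domains of bisections.
\end{rem}

\end{document}
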